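\documentclass[11pt,reqno]{amsart}
\usepackage[colorlinks=true,allcolors=blue]{hyperref}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{fullpage}
\usepackage[T1]{fontenc}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Qbar}{\overline{\mathbb{Q}}}
\newcommand{\mc}{\mathcal}
\newcommand{\eps}{\varepsilon}
\newcommand{\et}{\mathrm{\acute{e}t}}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Aut}{Aut}

\title{Infinite class field towers on arithmetic surfaces over $\Z$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The unit distance conjecture was disproved using infinite unramified towers of
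number fields with a split prime. We construct such towers in dimension two: there
is a regular projective arithmetic surface over $\Z$, with a section, whose \'etale
fundamental group is infinite. In particular, a curve over $\Q$ can have an infinite
tower of \'etale covers in which a rational point splits completely, and we give an
explicit such curve of genus $73$. Specialization yields class field towers with one
fixed infinite Galois group and any prescribed finite set of split primes.
\end{abstract}

\maketitle

\section{Introduction}

The arithmetic input to the disproof of the unit distance conjecture \cite{Remarks}
is an infinite unramified tower of number fields in which a given prime splits
completely. Our main result is that such towers exist one dimension higher, with
constant field $\Q$, and with a rational point in the role of the prime.

\begin{theorem}\label{thm:main}
There is a regular integral scheme $\mc Y$, projective and flat over $\Z$, whose
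generic fibre is a geometrically connected curve with a rational point, and whose
\'etale fundamental group is infinite.

More precisely, $\mc Y$ has a tower $\cdots\to\mc Y_2\to\mc Y_1\to\mc Y$ of finite
\'etale Galois covers, of unbounded $2$-power degree, with geometrically connected
fibres over $\Z$. Every rational point of $\mc Y$ splits completely in every
$\mc Y_j$.
\end{theorem}

If we allow ramification along the bad fibres, there is a small explicit example.

\begin{theorem}\label{thm:explicit}
Let $C/\Q$ be the smooth projective curve of genus $73$ given by
\[
 y^2=(x-1)(x-2)\cdots(x-148).
\]
There is a tower $\cdots\to C_2\to C_1\to C$ of geometrically connected \'etale
covers over $\Q$, of unbounded degree and Galois over $\PP^1_\Q$, in which both
points at infinity split completely. For every prime $p\ge149$, every $C_j$ has good
reduction at $p$ and satisfies $\#C_j(\F_p)\ge (g(C_j)-1)/36$.
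\end{theorem}

Thus $\Q((1/x))$ contains an infinite Galois extension of $\Q(x)$ with only finitely
many branch points, and a single tower of curves is asymptotically good over all
large prime fields. Specializing the tower of Theorem~\ref{thm:main} gives towers of
the kind used in \cite{Remarks}, with a Galois group that does not depend on the
split primes.

\begin{theorem}\label{thm:fields}
There are an infinite finitely generated pro-$2$ group $\Gamma$ and an integer $D$
with the following property. For every finite set $T$ of primes and every number
field $M$, there is a totally real Galois extension $L/\Q$ with group $\Gamma$,
linearly disjoint from $M$, such that every prime in $T$ splits completely in $L$ and
$L$ is everywhere unramified over a subfield of degree $D$.
\end{theorem}

These results concern the arithmetic behind the counterexample. They do not improve
either bound for the number of unit distances, for which see \cite{Sawin,OpenAI}.
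Nor do they decide whether the unit distance conjecture holds for points of $\Q^2$.
We return to that question in Section~\ref{sec:reflections}.

\subsection{History of the problem}
Minkowski's theorem says that $\Spec\Z$ is simply connected. Golod and Shafarevich
\cite{GS} showed that the ring of integers of a number field can have infinite
fundamental group. An arithmetic surface over such a ring, with a section, inherits
infinitely many covers from its base. The two-dimensional class field tower problem
asks whether there can be infinitely many covers that do not arise in this way. Over
$\Z$, it simply asks whether the fundamental group of a regular projective surface
with a section can be infinite.

The known results point towards finiteness. Katz and Lang \cite{KL} proved that
there are only finitely many abelian covers. Ihara \cite{Ihara94} and Bost
\cite{Bost} gave criteria for the fundamental group to be trivial, and Bost and
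Charles \cite{BC} gave criteria for it to be finite, which they applied to integral
models of modular curves.

There is a version of the problem that involves only the generic fibre. Given a
smooth projective curve $X$ over a field $K$ and a point $P\in X(K)$, consider the
compositum of all \'etale Galois covers of $X$ in which $P$ splits completely. Its
Galois group is the \emph{$K$-rational geometric fundamental group} studied by Frey,
Kani and V\"olklein \cite{FKV}. Over finite fields it can be infinite, by work of
Ihara \cite{Ihara83} and Serre \cite{Serre83}, and \cite{FKV} gives further examples
in positive characteristic. We know of no earlier example over a number field.
Theorem~\ref{thm:explicit} supplies one over $\Q$.

\subsection{Sketch of the proof}
A rational point on a curve of genus $g$ makes $\Gal(\Qbar/\Q)$ act on the geometric
pro-$2$ fundamental group. The covers in which the point splits correspond to the
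quotients on which the action is trivial. Suppose that the $2$-torsion of the
Jacobian is rational and that there are $s$ bad primes, counting $2$. Then the action
goes through a pro-$2$ group with at most $s+1$ generators. Making it trivial costs
$O(gs)$ relations, all in the Frattini subgroup, whereas the Golod--Shafarevich
inequality allows a number of order $g^2$. So we need a curve with far fewer bad
primes than its genus. A hyperelliptic curve branched at consecutive integers has
$s=O(g/\log g)$.

It remains to remove the ramification along the bad fibres. At odd primes it is tame.
Finitely many relations of high degree make it bounded, and a finite level of the
tower then absorbs it. At $2$ the ramification may be wild, so we use only covers that
are \'etale there from the outset. These form a free pro-$2$ group. We make its rank
at least $g$ by arranging the branch points in $2$-adically close pairs, which can be
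done inside an interval of length $O(g)$.

\subsection{Context for the proof}
Serre \cite{Serre83} applied the Golod--Shafarevich inequality to curves over finite
fields, where the Galois group of the base has a single generator. Our first step is
an adaptation of that argument. The new point is that over $\Q$ the relevant number
of generators can be made small compared with the genus. Adding relations of high
degree to an infinite tower is the technique of Hajir, Maire and Ramakrishna
\cite{HMR}, which is also discussed in \cite{Remarks}. The close pairs of branch
points come from the theory of hyperelliptic Mumford curves \cite{GvdP}, although we
need only an elementary computation with square roots.

\subsection{Organization of the paper}
Section~\ref{sec:proof} states three lemmas, deduces the theorems from them, and then
proves the lemmas. Section~\ref{sec:reflections} contains some comments.

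\section{Proof and further overview}\label{sec:proof}

\subsection{Statements of main lemmas}
Subgroups of profinite groups are closed, and generation is topological. The Frattini
subgroup $\Phi(G)$ of a pro-$2$ group $G$ is the subgroup generated by the squares.
We write $G_K$ for the absolute Galois group of a field $K$.

We use the Golod--Shafarevich theorem in the following form; see \cite{Ershov,Koch}.
Let $F$ be a free pro-$2$ group of rank $d$, and let $G$ be its quotient by finitely
many relations, the $i$th of which lies in term $e_i\ge2$ of the Zassenhaus
filtration. If $1-dt+\sum_i t^{e_i}<0$ for some $t\in(0,1)$, then $G$ is infinite.
The second term of the filtration is $\Phi(F)$, and every $2^k$-th power lies in term
$2^k$. Taking $t=2/d$ gives the following statement.

\begin{quote}
\textbf{(GS)} Suppose $d\ge3$ and $G$ is the quotient of $F$ by fewer than $d^2/4$
relations, all in $\Phi(F)$. Then $G$ is infinite. For any $\gamma_1,\dots,\gamma_l\in G$
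and all large $k$, it remains infinite when the relations $\gamma_i^{2^k}=1$ are
added.
\end{quote}

Let $B$ be a set of $2n$ integers, with $n\ge3$. Let $S$ consist of $2$ and the
primes dividing a difference of two distinct elements of $B$. Put
$\mc U=\PP^1_{\Z[1/S]}\setminus B$, with generic fibre $U$, and use the section
$\infty$ as base point. Let $C$ be the smooth projective curve
\[
 y^2=\prod_{a\in B}(x-a).
\]
It has genus $n-1$, good reduction outside $S$, and two rational points above
$\infty$. We take one of them, $\infty_+$, as the base point of $C$.

Let $\Pi$ be the maximal pro-$2$ quotient of $\pi_1(U_{\Qbar})$ in which all inertia
groups have order at most $2$. By Riemann's existence theorem it has the pro-$2$
presentation
\begin{equation}\label{eq:presentation}
 \Pi=\bigl\langle x_1,\dots,x_{2n-1}\ \big|\ x_1^2,\ \dots,\ x_{2n-1}^2,\
 (x_1\cdots x_{2n-1})^2\bigr\rangle .
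\end{equation}
The double cover $C$ corresponds to a subgroup $\Pi_C$ of index $2$, which is the
maximal pro-$2$ quotient of $\pi_1(C_{\Qbar})$. We have
\begin{equation}\label{eq:frattini}
 \Phi(\Pi_C)=\Phi(\Pi).
\end{equation}
Indeed, the left side is contained in the right, and their indices in $\Pi$ are
$2\cdot2^{2(n-1)}$ and $2^{2n-1}$.

The first lemma counts the relations needed to split the point $\infty$.

\begin{lemma}\label{lem:split}
There is a normal subgroup $N_0$ of $\Pi$, normally generated by at most
$(2n-1)(|S|+1)$ elements of $\Phi(\Pi)$, with the following property. The map
$\pi_1(U_{\Qbar})\to\Pi/N_0$ extends to a homomorphism $\pi_1(\mc U)\to\Pi/N_0$ that
is trivial on the section $\infty$.
\end{lemma}

We call $\Gamma=\Pi/N$ \emph{admissible} if $N$ is normal in $\Pi$ and
$N_0\subseteq N\subseteq\Pi_C$. We then put $\Gamma_C=\Pi_C/N$. By
Lemma~\ref{lem:split}, every open normal subgroup $H$ of $\Gamma$ contained in
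$\Gamma_C$ defines a smooth projective curve $Y_H$ over $\Q$. It is geometrically
connected and Galois over $\PP^1_\Q$ with group $\Gamma/H$, and $\infty$ splits
completely in it.

For $H=\Gamma_C$ we get the quadratic twist of $C$ in which $\infty$ splits, which is
$C$ itself. In general $Y_H\to C$ is \'etale, because the inertia groups above $B$
have order $2$ in both curves. These covers define a homomorphism
\[
 \rho_\Gamma\colon\pi_1(C)\longrightarrow\Gamma_C
\]
that is trivial on the section $\infty_+$.

Let $\mc C$ be the minimal regular projective model of $C$ over $\Z$ whose reduced
fibres have normal crossings \cite[\S9.3.4]{Liu}. It is smooth over $\Z[1/S]$, and
automorphisms of $C$ extend to it. Let $\mc C_H$ be the normalization of $\mc C$ in
$Y_H$. We will use purity of the branch locus \cite[X, 3.1]{SGA1}: a finite normal
cover of a regular scheme is \'etale if it is unramified in codimension one. The
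cover $Y_H$ extends to an \'etale cover of $\mc U$, so it is unramified along the
fibres of $\mc C$ outside $S$. Hence
\begin{equation}\label{eq:good}
 \mc C_H\to\mc C\ \text{ is \'etale over }\ \Z[1/S].
\end{equation}

The next two lemmas deal with the primes in $S$.

\begin{lemma}\label{lem:two}
Choose $m$ with $8n\le2^m<16n$, and let
\[
 B=\{1,\dots,n\}\cup\{2^m+1,\dots,2^m+n\}.
\]
Then $\Pi$ has a normal subgroup $N_2\subseteq\Pi_C$ with the following properties.
\begin{enumerate}
\item The group $\Pi_C/N_2$ is a free pro-$2$ group of finite rank at least $n-1$.
\item If $\Gamma=\Pi/N$ is admissible and $N_2\subseteq N$, then every
$\mc C_H\to\mc C$ is \'etale above $2$.
\end{enumerate}
\end{lemma}

\begin{lemma}\label{lem:odd}
Let $\Gamma$ be admissible. Suppose that every $\mc C_H\to\mc C$ is \'etale above
$2$. Suppose also that $\rho_\Gamma$ has finite inertia group along each irreducible
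component of each fibre of $\mc C$ above an odd prime of $S$. Then there are an open
normal subgroup $\Gamma'$ of $\Gamma$, contained in $\Gamma_C$, and a regular
projective model $\mc Y$ of $Y_{\Gamma'}$ over $\Z$, such that for every
$H\subseteq\Gamma'$ the cover $Y_H\to Y_{\Gamma'}$ extends to a finite \'etale Galois
cover of $\mc Y$.
\end{lemma}

\begin{proof}[Proof of Theorem~\ref{thm:explicit}]
Take $B=\{1,\dots,148\}$, so that $S$ consists of the $34$ primes below $148$. By
\eqref{eq:presentation} and Lemma~\ref{lem:split}, the group $\Gamma=\Pi/N_0$ has a
presentation with $147$ generators and at most
\[
 148+147\cdot35=5293<147^2/4
\]
relations, all in the Frattini subgroup of the free group. By (GS) it is infinite.
Choose a strictly decreasing sequence of open normal subgroups $H_j$ contained in
$\Gamma_C$, and put $C_j=Y_{H_j}$.

Good reduction at $p\ge149$ follows from \eqref{eq:good}. Let $d_j$ be the degree of
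$C_j\to C$. Then $g(C_j)-1=72d_j$. The $2d_j$ rational points above $\infty$ remain
distinct modulo $p$, since the cover is \'etale over $\mc U$. This gives the stated
bound.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Take $B$ as in Lemma~\ref{lem:two}. Since $B\subseteq[1,17n]$, Chebyshev's estimate
gives $|S|=O(n/\log n)$. Put $\Gamma^1=\Pi/N_0N_2$, which is admissible.

Since $\Pi_C$ has index $2$ in $\Pi$, the subgroup $N_0$ is normally generated
\emph{in $\Pi_C$} by at most $2(2n-1)(|S|+1)$ elements. By \eqref{eq:frattini} they
lie in $\Phi(\Pi_C)$. Therefore $\Gamma^1_C$ is the quotient of the free pro-$2$ group
$\Pi_C/N_2$, of rank $d\ge n-1$, by $O(n^2/\log n)$ relations in its Frattini
subgroup. Fix $n$ so large that this number is less than $(n-1)^2/4$. Then (GS)
applies to $\Gamma^1_C$.

Let $E$ be an irreducible component of a fibre of $\mc C$ above an odd prime of $S$.
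There are finitely many such $E$. The inertia group of $\rho_{\Gamma^1}$ along $E$ is
a pro-$2$ group and the residue characteristic is odd. It is therefore tame, and so
is generated by one element $\gamma_E$. Let $\Gamma$ be the quotient of $\Gamma^1$ by
the normal subgroup generated by all the $\gamma_E^{2^k}$. Fix
$\theta\in\Gamma^1\setminus\Gamma^1_C$. Then $\Gamma_C$ is obtained from $\Gamma^1_C$
by killing the $2^k$-th powers of the finitely many elements $\gamma_E$ and
$\theta\gamma_E\theta^{-1}$. By (GS), we can choose $k$ so that $\Gamma_C$ is
infinite.

By Lemma~\ref{lem:two}(2) and our choice of relations, $\Gamma$ satisfies the
hypotheses of Lemma~\ref{lem:odd}. Let $\Gamma'$ and $\mc Y$ be as in that lemma. The
generic fibre $Y_{\Gamma'}$ is geometrically connected, and has rational points above
$\infty$. As $\Gamma'$ is infinite, it contains a strictly decreasing sequence of open
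normal subgroups $H_j$ of $\Gamma$. Let $\mc Y_j\to\mc Y$ be the \'etale cover
extending $Y_{H_j}\to Y_{\Gamma'}$. Each $\mc Y_j$ is regular, projective and flat over
$\Z$, with geometrically connected generic fibre. By Zariski's connectedness theorem
all its fibres are geometrically connected. The degrees are unbounded, so
$\pi_1(\mc Y)$ is infinite.

Finally, a rational point of $\mc Y$ extends to a section. The pullback of $\mc Y_j$
along it is a finite \'etale cover of $\Spec\Z$, and is therefore trivial.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:fields}]
Keep $\Gamma$, $\Gamma'$ and $\mc Y$ from the preceding proof. Put $Y=Y_{\Gamma'}$ and
$D=[\Gamma:\Gamma']$. For $t\in\Q\setminus B$, specialization at $x=t$ gives a
homomorphism $\rho_t\colon G_\Q\to\Gamma$, defined up to conjugacy.

We first show that if $t$ is sufficiently close to $\infty$ in $\PP^1(\Q_p)$, then
$\rho_t$ is trivial on the decomposition groups at $p$. The cover $Y\to\PP^1$ is
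\'etale and completely split at $\infty$. By the implicit function theorem, its fibre
above such a $t$ consists of $\Q_p$-points, each with the same reduction in
$\mc Y(\F_p)$ as a rational point above $\infty$. Every \'etale cover of $\mc Y$ splits
above that rational point, hence above its reduction. By Hensel's lemma it splits
above the $\Q_p$-point as well. This proves the claim, with one neighbourhood serving
for the whole tower. Similarly, if $t>\max B$, then $\rho_t$ kills complex conjugation.
Indeed, the real interval from $t$ to $\infty$ avoids the branch points, and the fibre
above $\infty$ is real.

Next, the group $\Gamma/\Phi(\Gamma)$ is finite, and $Y_{\Phi(\Gamma)}$ is
geometrically connected. By Hilbert's irreducibility theorem, $\rho_t(G_M)$ surjects
onto $\Gamma/\Phi(\Gamma)$ for all $t$ outside a thin subset of $\Q$. The complement of
a thin set is dense in $\prod_{v\in T\cup\{\infty\}}\PP^1(\Q_v)$; see
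\cite[Chapter~3]{SerreTopics}. So we may choose such a $t$ satisfying the local
conditions above at $\infty$ and at every prime of $T$. By the Frattini property,
$\rho_t(G_M)=\Gamma$.

Let $L$ be the fixed field of the kernel of $\rho_t$. It has group $\Gamma$, is
linearly disjoint from $M$, is totally real, and is completely split at $T$. The field
$K=L^{\Gamma'}$ has degree $D$ and is the residue field of the point of $Y$ above $t$.
By properness, this point extends to a morphism $\Spec\mc O_K\to\mc Y$. The pullbacks
of the \'etale covers in Lemma~\ref{lem:odd} exhaust $L$, so $L/K$ is unramified.
\end{proof}

\subsection{Proofs of main lemmas}

\begin{proof}[Proof of Lemma~\ref{lem:split}]
The scheme $\mc U$ is the complement of an \'etale divisor in a smooth proper curve
over $\Z[1/S]$. It has the section $\infty$, and $2$ is invertible on the base.
Grothendieck's homotopy sequence \cite[XIII, 4.3 and 4.4]{SGA1} therefore gives a
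quotient of $\pi_1(\mc U)$ of the form
\[
 \pi_1(U_{\Qbar})^{(2)}\rtimes G_S,\qquad G_S=\pi_1(\Spec\Z[1/S]).
\]
Here the superscript denotes the maximal pro-$2$ quotient, and the splitting is given
by $\infty$. Each branch point is rational, so $G_S$ preserves the conjugacy class of
each inertia group. It follows that $G_S$ acts on $\Pi$, and that $\pi_1(\mc U)$
surjects onto $\Pi\rtimes G_S$.

The $\F_2$-vector space $\Pi/\Phi(\Pi)$ is spanned by the images of the inertia groups.
Each has order $2$ and is preserved by $G_S$. So $G_S$ acts trivially on
$\Pi/\Phi(\Pi)$. The automorphisms of a finitely generated pro-$2$ group that are
trivial on its Frattini quotient form a pro-$2$ group \cite[Chapter~5]{DDMS}. Hence the
image $A$ of $G_S$ in $\Aut(\Pi)$ is a pro-$2$ group.

Every quadratic field unramified at the primes outside $S$ lies in
$\Q(\sqrt{-1},\sqrt p:p\in S)$. Thus $A/\Phi(A)$ has dimension at most $|S|+1$, and
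$A$ is generated by elements $\sigma_1,\dots,\sigma_{|S|+1}$. Let $N_0$ be the normal
subgroup of $\Pi$ generated by the elements
\[
 \sigma_j(x_i)\,x_i^{-1}\qquad(1\le i\le2n-1,\quad 1\le j\le|S|+1).
\]
They lie in $\Phi(\Pi)$, because $A$ acts trivially on the Frattini quotient.

Let $q\colon\Pi\to\Pi/N_0$ be the quotient map. The homomorphisms $q\circ\sigma_j$ and
$q$ agree on the generators $x_i$, so they are equal. The set of $\sigma\in A$ with
$q\circ\sigma=q$ is a closed subgroup containing every $\sigma_j$, so it is all of
$A$. Therefore $(g,\sigma)\mapsto q(g)$ is a homomorphism
$\Pi\rtimes G_S\to\Pi/N_0$, and it is trivial on $G_S$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:two}]
Let $R\subset\Qbar$ be a strict henselization of $\Z_{(2)}$, with fraction field $K$.
Let $F$ be the maximal pro-$2$ quotient of $\pi_1(\mc C_R)$. Since $\mc C_R$ is regular
and connected, the map
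\[
 \pi_1(C_K)=\pi_1(C_{\Qbar})\rtimes G_K\longrightarrow F
\]
is surjective. The splitting here is given by $\infty_+$. This point extends to a
section over $R$, and $\Spec R$ is simply connected, so the map is trivial on $G_K$.
It thus induces a surjection $\Pi_C\to F$. Let $N_2$ be its kernel.

The hyperelliptic involution extends to $\mc C$. It therefore preserves the class of
covers of $C_{\Qbar}$ that come from \'etale covers of $\mc C_R$. The outer
automorphism of $\Pi_C$ that it induces is conjugation by an element of
$\Pi\setminus\Pi_C$. Hence $N_2$ is normal in $\Pi$.

\emph{Proof of (2).} Suppose $N_2\subseteq N$. The restriction of $\rho_\Gamma$ to
$\pi_1(C_K)$ and the composite $\pi_1(C_K)\to F\to\Gamma_C$ agree on
$\pi_1(C_{\Qbar})$, and both are trivial on $G_K$. So they are equal. This says that
each $(Y_H)_K$ extends to an \'etale cover of $\mc C_R$. Normalization commutes with
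the ind-\'etale base change $\Z_{(2)}\to R$, so this extension is $(\mc C_H)_R$. By
faithfully flat descent, $\mc C_H\to\mc C$ is \'etale above $2$.

\emph{The group $F$ is free.} It suffices to show that $H^2(F,\F_2)=0$. The natural
maps
\[
 H^2(F,\F_2)\longrightarrow H^2(\pi_1(\mc C_R),\F_2)\longrightarrow
 H^2_{\et}(\mc C_R,\F_2)
\]
are injective by the five-term exact sequences, since neither the kernel of
$\pi_1(\mc C_R)\to F$ nor the universal cover of $\mc C_R$ has nonzero first
cohomology with $\F_2$ coefficients. By proper base change, the last group is
$H^2_{\et}(X,\F_2)$, where $X$ is the special fibre, a proper curve over
$\overline{\F}_2$. The Artin--Schreier sequence gives an exact sequence
\[
 H^1(X,\mc O_X)\xrightarrow{\ \mathrm{Frob}-1\ }H^1(X,\mc O_X)\longrightarrow
 H^2_{\et}(X,\F_2)\longrightarrow H^2(X,\mc O_X)=0 .
\]
The first map is surjective, as it is for any Frobenius-semilinear endomorphism of a
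finite-dimensional $\overline{\F}_2$-vector space. Hence $H^2_{\et}(X,\F_2)=0$.

\emph{The rank of $F$.} It is finite because $F$ is a quotient of $\Pi_C$. For the
lower bound, put
\[
 f_i=(x-i)(x-i-2^m)=(x-i)^2\Bigl(1-\frac{2^m}{x-i}\Bigr)\qquad(1\le i\le n).
\]
The $f_i$ are independent modulo squares in $\Qbar(x)$, and their product is $y^2$.
They therefore span a subgroup of rank $n-1$ modulo squares in $\Qbar(C)$. Each has
even divisor on $C$, so adjoining $\sqrt{f_i}$ gives an \'etale double cover of $C$.
It suffices to show that these covers extend to \'etale covers of
$\mc C_{\Z_{(2)}}$.

Let $v$ be the valuation of $\Q(C)$ attached to a component of the fibre of $\mc C$ at
$2$, normalized by $v(2)=1$. If $v(x-i)<m-2$, then $f_i=(x-i)^2(1+4u)$ with $v(u)>0$.
By Hensel's lemma applied to $w^2+w=u$, the function $f_i$ is then a square in the
completion at $v$.

At most one index $i$ can satisfy $v(x-i)\ge m-2$. For two such indices $i\ne j$ we
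would have $2^{m-2}\mid i-j$, whereas $0<|i-j|<n\le2^{m-3}$. So all but at most one of
the $f_i$ are squares in the completion. Their product is a square, so all of them
are. Each double cover is thus unramified at $v$, and purity completes the proof.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:odd}]
For a closed point $z\in\mc C$, let $I_z\subseteq\Gamma_C$ be the inertia group at $z$
of the system of covers $\mc C_H$. It is defined up to conjugacy. By \eqref{eq:good}
and the hypothesis at $2$, it is trivial unless $z$ lies above an odd prime of $S$.

Suppose that $z$ lies above such a prime. Near $z$ the covers are ramified only along
the reduced fibre, which is a normal crossings divisor. The ramification is tame,
because the Galois groups are $2$-groups. By Abhyankar's lemma
\cite[XIII, 5.2 and 5.3]{SGA1}, the group $I_z$ is abelian and is generated by inertia
groups along the one or two components through $z$. By hypothesis these are finite, so
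$I_z$ is finite.

If $z$ lies on just one component, then $I_z$ is an inertia group of that component.
There are finitely many components and finitely many crossing points. Hence the groups
$I_z$ fall into finitely many conjugacy classes of finite subgroups. We may therefore
choose an open normal subgroup $\Gamma'$ of $\Gamma$, contained in $\Gamma_C$, that
meets every $I_z$ trivially.

Let $H\subseteq\Gamma'$ be open and normal in $\Gamma$. The inertia groups for the
action of $\Gamma'/H$ on $\mc C_H$ are conjugates of the groups $(I_zH\cap\Gamma')/H$.
These are trivial, since $I_zH\cap\Gamma'=(I_z\cap\Gamma')H=H$. The quotient of
$\mc C_H$ by $\Gamma'/H$ is $\mc C_{\Gamma'}$. So $\mc C_H\to\mc C_{\Gamma'}$ is a
finite \'etale Galois cover \cite[V, \S2]{SGA1}.

By Lipman's theorem \cite{Lipman}, there is a projective resolution of singularities
$\mc Y\to\mc C_{\Gamma'}$ that is an isomorphism on generic fibres. The covers
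$\mc C_H\times_{\mc C_{\Gamma'}}\mc Y\to\mc Y$ are the required extensions.
\end{proof}

\begin{remark}
The groups we obtain are far from being linear. Zelmanov \cite{Zelmanov} proved that a
pro-$p$ group satisfying the Golod--Shafarevich inequality contains a nonabelian free
pro-$p$ group. This applies to $\Gamma_C$ in the proof of Theorem~\ref{thm:main}, and
hence to its open subgroup $\Gamma'$, which is a quotient of $\pi_1(\mc Y)$.
\end{remark}

\section{Reflections}\label{sec:reflections}

Take $T=\{5\}$ in Theorem~\ref{thm:fields}. The finite subfields $L_j$ of $L$ are
totally real and have bounded root discriminant, and $5$ splits completely in the CM
fields $L_j(i)$. This is the input required in \cite[Section~2]{Remarks}. So
counterexamples to the unit distance conjecture, split at any prescribed primes, can
all be obtained by specializing a single tower of curves over $\Q$.

One would like to avoid the specialization, since it is the step that introduces
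algebraic numbers of large degree. Theorem~\ref{thm:main} removes one obstacle: there
are towers with constant field $\Q$, with no ramification, and with a number of
rational points proportional to the genus. The rest of this paragraph is only a
description of where our attempt stops. The pigeonhole argument of \cite{Remarks} uses
a finite class group, and here that group is replaced by a Mordell--Weil group whose
rank we cannot bound below the number of split points. Even with that difficulty
overcome, the points would have coordinates in a function field. To move them into
$\Q^2$ one would need a rational point that distinguishes exponentially many
functions, on a curve that has only finitely many rational points. We therefore make
no claim about rational counterexamples to the unit distance conjecture, or about
integer analogues of the sum--product counterexample in \cite{BSSZ}.

Two questions about the towers themselves remain. Can the surface in
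Theorem~\ref{thm:main} be semistable over $\Z$? Can a smooth projective curve over the
ring of integers of a number field have an infinite tower of \'etale covers with
geometrically connected fibres? A positive answer to the second question would give
curves of unbounded genus with good reduction everywhere over one fixed number field.

\end{document}
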